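\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\numberwithin{equation}{section}
\numberwithin{table}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ee}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\cE}{\mathcal E}
\newcommand{\Er}{\mathcal E_{\rm rad}}
\newcommand{\Ea}{\mathcal E_{\rm ang}}
\newcommand{\Lcl}{L^{\rm cl}_{0,d}}
\newcommand{\Ei}{\mathrm E}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\artanh}{artanh}

\begin{document}

\title[Lewis bases and the CLR inequality]{Lewis bases and improved constants in the Cwikel--Lieb--Rozenblum inequality}
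\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Schr\"odinger operators, bound states, Cwikel--Lieb--Rozenblum inequality, Lieb--Thirring inequality, Lewis basis, von Neumann entropy}
\subjclass[2020]{Primary 35P15; Secondary 81Q10, 46E35}

\begin{abstract}
We lower the best known constant in the Cwikel--Lieb--Rozenblum (CLR) inequality for $-\Delta+V$ in every dimension $d\ge3$. The ratio of the optimal to the semi-classical constant is shown to be at most $6.5$ for $d=3$ and $5.5$ for $d=4$, which improves Lieb's bounds from 1976. For $d\ge5$ the ratio is at most $4.87$, and its upper limit as $d\to\infty$ is at most $2\ee/\sqrt3<3.14$; the bounds of Carvalho Corso and Ried in these dimensions all exceed $5.34$. The proof puts the negative subspace in Lewis position. This leads to a variational problem in which the potential no longer appears, and we estimate it by entropy production, truncation and tensor powers.
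\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For $d\ge3$, the CLR inequality \cite{Cwi77,Lie76,Roz72} bounds the number of negative eigenvalues of a Schr\"odinger operator in $L^2(\R^d)$ by
\begin{equation}\label{eq:CLR}
N_0(-\Delta+V)\le L_{0,d}\int_{\R^d}V_-(x)^{d/2}\dd x .
\end{equation}
Here $L_{0,d}$ is the optimal constant. It is usually measured in units of the semi-classical constant $\Lcl=(4\pi)^{-d/2}/\Gamma(1+d/2)$.

Hundertmark, Kunstmann, Ried and Vugalter \cite{HKRV23} bounded $L_{0,d}$ in terms of a one-dimensional variational problem, and Carvalho Corso and Ried \cite{CCR24} solved that problem exactly. The resulting bound on $L_{0,d}/\Lcl$ decreases to $4\pi^2\ee^{-2}\approx5.343$ as $d\to\infty$, see also \cite{CC24}. It has been the best available one for $d\ge5$, and no choice of trial functions in that method can improve it. For $d=3,4$ the best bounds have remained those of Lieb \cite{Lie76,Lie80}.

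To get below these values we study a different variational problem. Throughout the article,
\[
p\coloneqq\frac d{d-2},\qquad b\coloneqq p-1=\frac2{d-2}.
\]

\begin{definition}[Lewis families]\label{def:lewis}
A map $u\in C_c^\infty(\R^d;\R^N)$, $N\ge1$, is a \emph{Lewis family} if
\begin{equation}\label{eq:lewis}
\int_{\R^d}|u|^{2b}\,u_iu_j\dd x=\delta_{ij}\qquad\text{for }1\le i,j\le N .
\end{equation}
For such $u$ we set
\begin{equation}\label{eq:VP}
\cE\coloneqq\int_{\R^d}|\nabla u|^2\dd x,\qquad R(u)\coloneqq\frac1{\Lcl}\Big(\frac N{\cE}\Big)^{d/2},\qquad\text{and}\qquad R_d\coloneqq\sup_uR(u),
\end{equation}
where the supremum runs over Lewis families of all sizes $N$.
\end{definition}

We always write $r=|u|$, and $\omega=u/r$ on $\{r>0\}$. The trace of \eqref{eq:lewis} gives $\int r^{2p}=N$. The energy splits into a radial and an angular part,
\[
\cE=\Er+\Ea,\qquad \Er\coloneqq\int|\nabla r|^2\dd x,\qquad \Ea\coloneqq\int_{\{r>0\}} r^2|\nabla\omega|^2\dd x,
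\]
and we call $\eta\coloneqq\Er/\cE\in(0,1]$ the \emph{radial fraction} of $u$.

\subsection{Main results}

Our first theorem says that $R_d$ controls the CLR constant and gives explicit bounds on it.

\begin{theorem}[CLR bound]\label{thm:main}
For every $d\ge3$,
\[
\frac{L_{0,d}}{\Lcl}\le R_d\le
\begin{cases}
6.5,&d=3,\\
5.5,&d=4,\\
4.87,&d\ge5.
\end{cases}
\]
Moreover, as $d\to\infty$,
\begin{equation}\label{eq:asym}
R_d\le\frac{2\ee}{\sqrt3}+\mathcal O\Big(\frac{\sqrt{\log d}}{d}\Big).
\end{equation}
\end{theorem}

These numbers come from two inequalities that keep track of the radial fraction. To state them, let
\begin{align*}
A_d&\coloneqq\Gamma\Big(1+\frac d2\Big)\Big(\frac{2\ee}d\Big)^{d/2},&
\Lambda_d&\coloneqq\frac{d^2-2d+\frac43}{(d-2)^2},\\
B_d&\coloneqq\frac2{\sqrt3}\Big(1+\frac2d\Big)^{d/2},&
\delta_d&\coloneqq\frac8{(d+2)(d-2)^2}.
\end{align*}

\begin{theorem}[Energy of Lewis families]\label{thm:energy}
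Let $d\ge3$ and let $u$ be a Lewis family with radial fraction $\eta$. Then
\begin{equation}\label{eq:entropybound}
R(u)\le A_d\exp\bigg(\frac d2\int_0^1\log\big(1-\eta+\Lambda_d\,\eta\,(1-y^2)\big)\dd y\bigg)
\end{equation}
and
\begin{equation}\label{eq:LTbound}
R(u)\le B_d\big(1+\sqrt{\delta_d\,\eta}\,\big)^d .
\end{equation}
\end{theorem}

\subsection{Comparison with earlier CLR bounds}

Table~\ref{tab:CLR} lists the values that our proof gives in individual dimensions.

\begin{table}[ht]
\centering
\begin{tabular}{|c|c|c|c|}
\hline
$d$ & This article & Previous bound & Reference\\
\hline
3 & 6.50 & 6.85 & \cite{Lie76,Lie80}\\
4 & 5.50 & 6.03 & \cite{Lie76,Lie80}\\
5 & 4.87 & 5.89 & \cite{CCR24}\\
6 & 4.58 & 5.70 & \cite{CCR24}\\
7 & 4.72 & 5.60 & \cite{CCR24}\\
8 & 4.78 & 5.54 & \cite{CCR24}\\
9 & 4.78 & 5.49 & \cite{CCR24}\\
10 & 4.73 & 5.46 & \cite{CCR24,CC24}\\
20 & 4.18 & 5.37 & \cite{CCR24,CC24}\\
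100 & 3.42 & 5.34 & \cite{CCR24,CC24}\\
$d\to\infty$ & 3.14 & 5.34 & \cite{CCR24}\\
\hline
\end{tabular}
\vspace{0.2cm}
\caption{Upper bounds on $L_{0,d}/\Lcl$.}\label{tab:CLR}
\end{table}

In three dimensions we obtain $L_{0,3}<0.1098$, in place of Lieb's $0.1156$. (Lieb's constant is often rounded to $0.116$, which corresponds to the ratio $6.869$ listed in \cite{CCR24}.) For $d\ge5$ the gain is $17\%$ at $d=5$ and $41\%$ in the limit $d\to\infty$.

The factor $2/\sqrt3$ in \eqref{eq:asym} and \eqref{eq:LTbound} comes from the recent bound of Read and Schulz \cite{RS26} on the Lieb--Thirring (LT) constant for the sum of the eigenvalues. That bound replaced the factor $1.44655$ obtained in \cite{CCR24} by the method of \cite{FHJN21}, but it does not concern the number of eigenvalues. Our argument turns any LT bound into a CLR bound. In particular, if the LT inequality holds with the semi-classical constant in high dimensions, as conjectured, then \eqref{eq:asym} holds with $\ee$ in place of $2\ee/\sqrt3$. The result of \cite{RS26} is not used for $d\le6$.

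\begin{remark}[Scope]
We do not expect our constants to be optimal. For $d=3,4$ the conjectured ratios are $8/\sqrt3\approx4.62$ and $3$, which come from the Sobolev inequality \cite{GGM78}. The proofs use the chain rule, so they cover the Laplacian with scalar potentials. We make no claim about the fractional and operator-valued cases that are also treated in \cite{CCR24}.
\end{remark}

\subsection{Outline of the proofs}

By a theorem of Lewis \cite{Lew78} from the local theory of Banach spaces, every finite-dimensional subspace of $L^{2p}$ has a basis satisfying \eqref{eq:lewis}. Applied to a negative subspace of $-\Delta+V$, it replaces the arbitrary potential by the weight $r^{2b}$. The advantage is that the gradient of this weight is controlled by $\Er$. We use this in three ways.

\begin{enumerate}
\item[(i)] The functions $r^bu_j$ are orthonormal in $L^2$. We add Gaussian noise in momentum to the projection onto their span and estimate the growth of the von Neumann entropy. This follows the pattern of Stam's argument \cite{Sta59}, with the quantum de Bruijn identity of K\"onig and Smith \cite{KS14} and the entropy inequality of Frank and Lieb \cite{FL12}. Testing the entropy production against vector fields adapted to $r$ gives \eqref{eq:entropybound}.
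\item[(ii)] We apply the LT inequality to truncations of $u$ at all heights and average, which gives \eqref{eq:LTbound}. For a single function, truncation is a standard route to Sobolev inequalities \cite{BCLS95}. For orthonormal families, localization by functions of the density was used by Seiringer and Solovej \cite{SS23} to strengthen Nam's LT inequality with gradient error \cite{Nam18}.
\item[(iii)] Lieb's proof bounds a sum over all Birman--Schwinger eigenvalues and then discards those below the threshold. For $d=3,4$ the exponent $p$ is an integer, and the components of $r\,\omega^{\otimes p}$ serve as trial functions showing that the discarded part cannot be small. Here the Sobolev inequality is applied to the rows of a kernel, as Li and Yau \cite{LY83} did for the heat kernel.
\end{enumerate}

For $d=5,6$, (i) is enough. In higher dimensions (i) is effective when $\eta$ is large and (ii) when $\eta$ is small. For $d=3,4$, (i) excludes small $\eta$ and (iii) handles the remaining range.

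\subsection{Overview of the article}

Section~\ref{sec:lewis} reduces the CLR inequality to problem \eqref{eq:VP}. The two parts of Theorem~\ref{thm:energy} are proved in Sections~\ref{sec:entropy} and~\ref{sec:LT}. Theorem~\ref{thm:main} is then derived for $d\ge5$ in Section~\ref{sec:high} and for $d=3,4$ in Section~\ref{sec:low}. Appendix~\ref{app} contains an elementary estimate on exponential integrals.

\section{Reformulation over Lewis families}\label{sec:lewis}

This section removes the potential from the problem. We include the short proof of the case of Lewis' theorem that we need.

\begin{lemma}[Lewis basis \cite{Lew78}]\label{lem:lewis}
Every $N$-dimensional subspace of $C_c^\infty(\R^d;\R)$ has a basis that is a Lewis family.
\end{lemma}

\begin{proof}
Let $v=(v_1,\dots,v_N)$ be any basis. The real $N\times N$ matrices $M$ with $\int|Mv|^{2p}\le N$ form a ball for a norm, hence a compact set. Let $M_0$ maximize the determinant on this set and put $u=M_0v$. Then $\det M_0>0$ and $\int|u|^{2p}=N$. By homogeneity, the identity matrix maximizes
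\[
M\mapsto\log\det M-\frac N{2p}\log\int|Mu|^{2p}\dd x
\]
among matrices with positive determinant. The vanishing of the derivative at the identity is \eqref{eq:lewis}.
\end{proof}

\begin{proposition}[Reduction]\label{prop:reduction}
For $d\ge3$ we have $L_{0,d}\le R_d\,\Lcl$.
\end{proposition}

\begin{proof}
We may assume that $V=-V_-\in L^{d/2}(\R^d)$. Suppose that $-\Delta+V$ has at least $N\ge1$ negative eigenvalues. The operator is real and $C_c^\infty$ is a form core, so its quadratic form is negative definite on an $N$-dimensional subspace of $C_c^\infty(\R^d;\R)$. For a Lewis basis $u$ of this subspace, H\"older's inequality gives
\[
\cE\le\int V_-r^2\dd x\le\|V_-\|_{d/2}\,N^{1-2/d}.
\]
Hence $N\le(N/\cE)^{d/2}\int V_-^{d/2}=R(u)\,\Lcl\int V_-^{d/2}$.
\end{proof}

\section{The entropy bound}\label{sec:entropy}

The goal of this section is \eqref{eq:entropybound}. Fix a Lewis family $u$ and an open ball $\Omega$ containing its support, and put
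\[
f\coloneqq r^bu=r^p\omega\in C_c^1(\Omega;\R^N),\qquad n\coloneqq|f|^2=r^{2p}.
\]
By \eqref{eq:lewis}, the components of $f$ are orthonormal in $L^2$. For $t\ge0$ let $\gamma_t$ be the operator on $L^2(\Omega)$ with kernel
\[
\gamma_t(x,x')\coloneqq\ee^{-t|x-x'|^2/2}\,f(x)\cdot f(x').
\]
If $\xi$ is a standard Gaussian vector in $\R^d$, then
\begin{equation}\label{eq:mixture}
\gamma_t=\mathbb E\sum_{j=1}^N\big|\ee^{\ii\sqrt t\,\xi\cdot x}f_j\big\rangle\big\langle\ee^{\ii\sqrt t\,\xi\cdot x}f_j\big| .
\end{equation}
Thus $\gamma_0$ is a projection of rank $N$. For all $t$ we have $0\le\gamma_t\le1$, the density of $\gamma_t$ is $n$, and $\Tr(-\Delta)\gamma_t=\|\nabla f\|_2^2+dNt$. We estimate the entropy $S(t)\coloneqq-\Tr\gamma_t\log\gamma_t$ from both sides.

\subsection{Entropy and entropy production}

For the upper bound we use the following theorem of Frank and Lieb \cite[Theorem 2.1]{FL12}. Let $\gamma\ge0$ be an operator on $L^2(\R^d)$ with trace one, and suppose that its position density $\rho$ and its momentum density $\widehat\rho$ are bounded. Here the Fourier transform has kernel $\ee^{-2\pi\ii k\cdot x}$. Then
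\begin{equation}\label{eq:FL}
-\Tr\gamma\log\gamma\le-\int\rho\log\rho\dd x-\int\widehat\rho\log\widehat\rho\dd k .
\end{equation}

\begin{lemma}[Upper bound]\label{lem:upper}
With $t_0\coloneqq\|\nabla f\|_2^2/(dN)$,
\[
S(t)\le-\int n\log n\dd x+\frac{dN}2\log\frac{\ee\,(t+t_0)}{2\pi}.
\]
\end{lemma}

\begin{proof}
Apply \eqref{eq:FL} to $\gamma_t/N$, extended by zero to $L^2(\R^d)$. Its momentum density is bounded by $|\Omega|/N$ and has second moment $d(t+t_0)/(4\pi^2)$. Gaussians maximize the entropy at a given second moment, so
\[
-\int\widehat\rho\log\widehat\rho\dd k\le\frac d2\log\frac{\ee\,(t+t_0)}{2\pi}.
\]
The terms $\log N$ arising on the two sides of \eqref{eq:FL} cancel.
\end{proof}

For fixed $t$, let $(\varphi_l)$ be a real orthonormal basis of $L^2(\Omega)$ with $\gamma_t\varphi_l=g_l\varphi_l$, and let $X^k_{lm}\coloneqq\langle\varphi_l,x_k\varphi_m\rangle$. For $0<s<1$ define
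\[
I(t,s)\coloneqq\sum_{k=1}^d\ \sum_{g_l+g_m>0}\frac{(X^k_{lm})^2(g_l-g_m)^2}{sg_l+(1-s)g_m}.
\]
The next lemma is the form of the de Bruijn identity that we need.

\begin{lemma}[Entropy production]\label{lem:bruijn}
For every $T>0$,
\[
S(T)\ge\frac12\int_0^T\int_0^1I(t,s)\dd s\dd t .
\]
\end{lemma}

\begin{proof}
Multiplication by $x_k$ is bounded on $L^2(\Omega)$. Hence $t\mapsto\gamma_t$ is smooth in trace norm, with $\partial_t\gamma_t=-\frac12\sum_k[x_k,[x_k,\gamma_t]]$.

Let $h(g)=-g\log g$ and $h_\epsilon(g)=h(g+\epsilon)-h(\epsilon)$ for $\epsilon>0$. The function $h_\epsilon$ is analytic near $[0,1]$ and vanishes at $0$, so
\begin{align*}
\frac{\mathrm d}{\mathrm dt}\Tr h_\epsilon(\gamma_t)&=\Tr h_\epsilon'(\gamma_t)\,\partial_t\gamma_t\\
&=\frac12\sum_{k,l,m}(X^k_{lm})^2(g_l-g_m)\big(\log(g_l+\epsilon)-\log(g_m+\epsilon)\big)\\
&=\frac12\int_0^1\sum_{k,l,m}\frac{(X^k_{lm})^2(g_l-g_m)^2}{sg_l+(1-s)g_m+\epsilon}\dd s .
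\end{align*}
We integrate over $[0,T]$. By concavity $h_\epsilon\le h$, so $\Tr h_\epsilon(\gamma_T)\le S(T)$. Also $\Tr h_\epsilon(\gamma_0)=Nh_\epsilon(1)\to0$ as $\epsilon\downarrow0$. Monotone convergence gives the claim.
\end{proof}

\subsection{A weighted uncertainty principle}

We bound $I(t,s)$ from below with an arbitrary weight $Z$. The factor $4s(1-s)$ in the last term is what reduces the cost of the radial energy.

\begin{lemma}[Lower bound]\label{lem:uncertainty}
For $t>0$, $0<s<1$ and real $Z\in C^1(\overline\Omega)$,
\begin{equation}\label{eq:uncertainty}
\begin{split}
I(t,s)\ge{}& d\int(2Z-tZ^2)\,n\dd x-\int Z^2n\,|\nabla\omega|^2\dd x\\
&-4s(1-s)\int\Big|Z\nabla\sqrt n+\tfrac12\sqrt n\,\nabla Z\Big|^2\dd x ,
\end{split}
\end{equation}
where all integrals are over $\{n>0\}$.
\end{lemma}

\begin{proof}
Fix $k$ and a real function $D\in C_c^\infty(\Omega)$. Consider the formally adjoint operators
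\[
P=Z\partial_k+\tfrac12(\partial_kZ)+D,\qquad P^\dagger=-Z\partial_k-\tfrac12(\partial_kZ)+D .
\]
If $g_l>0$, then $\varphi_l$ lies in the range of $\gamma_t$ and so belongs to $C_c^1(\Omega)$. Put $P_{lm}=\langle\varphi_l,P\varphi_m\rangle$ if $g_m>0$, and $P_{lm}=\langle P^\dagger\varphi_l,\varphi_m\rangle$ if $g_l>0$. The two definitions agree when both apply.

Let $q_k=Z\partial_k\sqrt n+\frac12\sqrt n\,\partial_kZ$. We have $f=\sqrt n\,\omega$ and $\omega\cdot\partial_k\omega=0$. Since $f$ is real, \eqref{eq:mixture} gives
\begin{align*}
\sum_{l,m}g_mP_{lm}^2&=\mathbb E\,\big\|P(\ee^{\ii\sqrt t\,\xi\cdot x}f)\big\|_2^2=\int\Big(tZ^2n+Z^2n|\partial_k\omega|^2+(q_k+D\sqrt n)^2\Big)\dd x,\\
\sum_{l,m}g_lP_{lm}^2&=\mathbb E\,\big\|P^\dagger(\ee^{\ii\sqrt t\,\xi\cdot x}f)\big\|_2^2=\int\Big(tZ^2n+Z^2n|\partial_k\omega|^2+(q_k-D\sqrt n)^2\Big)\dd x .
\end{align*}
Here and below, the double sums run over $g_l+g_m>0$. Both expressions are finite, so the next sum converges absolutely by the Cauchy--Schwarz inequality. By Parseval's identity,
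\begin{align*}
\sum_{l,m}P_{lm}X^k_{lm}(g_l-g_m)&=\sum_{g_l>0}g_l\,\langle x_k\varphi_l,(P^\dagger-P)\varphi_l\rangle\\
&=-\sum_{g_l>0}g_l\int x_k\,\partial_k(Z\varphi_l^2)\dd x=\int Zn\dd x .
\end{align*}
We now use $a^2/w\ge2aP_{lm}-wP_{lm}^2$ with $a=X^k_{lm}(g_l-g_m)$ and $w=sg_l+(1-s)g_m$. It shows that the $k$-th term of $I(t,s)$ is at least
\[
\int\Big((2Z-tZ^2)n-Z^2n|\partial_k\omega|^2-(1-s)(q_k+D\sqrt n)^2-s(q_k-D\sqrt n)^2\Big)\dd x .
\]
The functions $D\sqrt n$ are dense in $L^2(\{n>0\})$, so we may let $D\sqrt n\to(2s-1)q_k$. The last two terms then become $-4s(1-s)q_k^2$. Summing over $k$ proves \eqref{eq:uncertainty}.
\end{proof}

\subsection{Choice of the weight}

We choose $Z$ so that $\int_0^\infty Z^2\dd t$ is a multiple of $r^{-2b}$. Integration in time then converts the energy of $f$ into the energy of $u$.

\begin{proof}[Proof of \eqref{eq:entropybound}]
Let $\tau:[0,1]\to(0,\infty)$ be continuous, and set
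\[
\Theta\coloneqq\tau(s)\,r^{2b}=\tau(s)\,n^{2/d},\qquad Z\coloneqq\frac1{t+\Theta}.
\]
Inequality \eqref{eq:uncertainty} holds for this $Z$. Indeed, it holds for the smooth functions $Z_\epsilon=(t+\tau(s)(r^2+\epsilon)^b)^{-1}$. These satisfy $Z_\epsilon\le1/t$ and $\sqrt n\,|\nabla Z_\epsilon|\le2b\,r^b|\nabla r|/t$, so dominated convergence applies as $\epsilon\downarrow0$.

On $\{n>0\}$ we have $Z\nabla\sqrt n+\frac12\sqrt n\,\nabla Z=Z(1-\frac2d\Theta Z)\nabla\sqrt n$. The time integrals that we need are
\begin{gather*}
\int_0^T(2Z-tZ^2)\dd t=\log\Big(1+\frac T\Theta\Big)+\frac T{T+\Theta},\qquad\int_0^\infty Z^2\dd t=\frac1\Theta,\\
\int_0^\infty Z^2\Big(1-\frac2d\Theta Z\Big)^2\dd t=\frac1\Theta\Big(1-\frac2d+\frac4{3d^2}\Big)=\frac{\Lambda_d}{p^2\,\Theta}.
\end{gather*}
In the space variable,
\begin{gather*}
\int\frac{n|\nabla\omega|^2}\Theta\dd x=\frac{\Ea}{\tau(s)},\qquad\int\frac{|\nabla\sqrt n|^2}\Theta\dd x=\frac{p^2\Er}{\tau(s)},\\
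\int n\log\Theta\dd x=N\log\tau(s)+\frac2d\int n\log n\dd x .
\end{gather*}
Put $a(s)\coloneqq(\Ea+4s(1-s)\Lambda_d\Er)/(dN)$. Note that $\log(1+T/\Theta)\ge\log T-\log\Theta$, and that $T/(T+\Theta)\to1$ uniformly as $T\to\infty$. Lemmas~\ref{lem:bruijn} and~\ref{lem:uncertainty} therefore yield
\[
S(T)\ge-\int n\log n\dd x+\frac{dN}2\bigg(\log(\ee T)-\int_0^1\Big(\log\tau(s)+\frac{a(s)}{\tau(s)}\Big)\dd s\bigg)-o(1).
\]
We compare this with Lemma~\ref{lem:upper} and let $T\to\infty$. The finite term $\int n\log n$ cancels, and so does $\log T$. What remains is
\[
\int_0^1\Big(\log\tau(s)+\frac{a(s)}{\tau(s)}\Big)\dd s\ge\log(2\pi).
\]
Taking $\tau=a+\epsilon$ and letting $\epsilon\downarrow0$, we get $\int_0^1\log a\dd s\ge\log(2\pi/\ee)$. With $y=|2s-1|$ this reads
\[
\frac\cE N\,\exp\int_0^1\log\big(1-\eta+\Lambda_d\,\eta\,(1-y^2)\big)\dd y\ge\frac{2\pi d}\ee .
\]
Since $(2\pi d/\ee)^{-d/2}=A_d\Lcl$, this is \eqref{eq:entropybound}.
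\end{proof}

For the applications, three linearizations of \eqref{eq:entropybound} are enough.

\begin{corollary}[Linearized entropy bound]\label{cor:linear}
Every Lewis family satisfies
\begin{equation}\label{eq:linear}
R(u)\le A_d\big(\alpha(1-\eta)+\beta\Lambda_d\,\eta\big)^{d/2}
\end{equation}
for each of the pairs $(\alpha,\beta)=(1,\frac23)$, $(1.0086,\,0.6321)$ and $(1.071,\,0.5875)$.
\end{corollary}

\begin{proof}
Let $0\le w<1$. Divide the argument of the logarithm in \eqref{eq:entropybound} by $1-w^2y^2$ and apply Jensen's inequality. This gives \eqref{eq:linear} with
\[
\alpha=\kappa\int_0^1\frac{\mathrm dy}{1-w^2y^2},\qquad\beta=\kappa\int_0^1\frac{1-y^2}{1-w^2y^2}\dd y,\qquad\kappa=\exp\int_0^1\log(1-w^2y^2)\dd y .
\]
The value $w=0$ gives the first pair. For $w>0$ and $q=w^{-1}\artanh w$ we have
\[
\kappa=(1-w^2)\ee^{2q-2},\qquad\alpha=\kappa q,\qquad\beta=\kappa\,\frac{1-(1-w^2)q}{w^2}.
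\]
For $w=\frac35$ we get $q=\frac53\log2$, $\alpha=1.00855\ldots$ and $\beta=0.63207\ldots$ For $w=\frac67$ we get $q=\frac7{12}\log13$, $\alpha=1.07091\ldots$ and $\beta=0.58749\ldots$
\end{proof}

\section{From the LT inequality to Lewis families}\label{sec:LT}

Here we prove the second half of Theorem~\ref{thm:energy}. Read and Schulz \cite[Theorem 2]{RS26} showed that, in every dimension and for $0\le U\in L^{1+d/2}(\R^d)$,
\[
\Tr(-\Delta-U)_-\le\frac2{\sqrt3}\,\frac{2}{d+2}\,\Lcl\int U^{1+d/2}\dd x .
\]
Let $v\in H^1(\R^d;\R^N)$ have Gram matrix $\int vv^{\mathsf T}\le1$. Then $\int(U|v|^2-|\nabla v|^2)$ is at most $\Tr(-\Delta-U)_-$. Optimizing over $U$ gives the usual dual form,
\begin{equation}\label{eq:kinetic}
\int|\nabla v|^2\dd x\ge K\int|v|^{2+4/d}\dd x,\qquad K\coloneqq(B_d\Lcl)^{-2/d}.
\end{equation}

\begin{proof}[Proof of \eqref{eq:LTbound}]
For $\mu>0$ and $z\in\R$ let
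\[
\phi(t)\coloneqq\min\{\ee^{bt},\ee^{-\mu t}\},\qquad v_z\coloneqq\ee^{bz}\phi(\log r-z)\,u ,
\]
with $v_z=0$ where $r=0$. The map $v_z$ is Lipschitz and has compact support. Since $\ee^{bz}\phi(\log r-z)\le r^b$, its Gram matrix is at most $1$ by \eqref{eq:lewis}. Almost everywhere on $\{r>0\}$,
\[
\ee^{-2bz}|\nabla v_z|^2=\phi^2r^2|\nabla\omega|^2+(\phi+\phi')^2|\nabla r|^2,
\]
where $\phi$ and $\phi'$ are evaluated at $\log r-z$.

We apply \eqref{eq:kinetic} to $v_z$, multiply by $\ee^{-2bz}$ and integrate over $z\in\R$. We substitute $t=\log r-z$ and use $\int\phi\phi'=0$ and $2+4(1+b)/d=2p$. The result is
\[
\cE\int_\R\phi^2\dd t+\Er\int_\R(\phi')^2\dd t\ge KN\int_\R\phi^{2+4/d}\,\ee^{-4bt/d}\dd t .
\]
The three integrals are, in this order,
\[
\frac{b+\mu}{2b\mu},\qquad\frac{b+\mu}2,\qquad\frac1{2b}+\frac1{2\mu+4(b+\mu)/d}=\frac{b+\mu}{2b\mu}\Big(1+\frac{2b}{(d+2)\mu}\Big)^{-1}.
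\]
Set $\sigma=b\mu$ and note that $\delta_d=2b^2/(d+2)$. Then
\[
\cE\,(1+\sigma\eta)\Big(1+\frac{\delta_d}\sigma\Big)\ge KN .
\]
The choice $\sigma=\sqrt{\delta_d/\eta}$ gives $\cE(1+\sqrt{\delta_d\eta})^2\ge KN$, which is \eqref{eq:LTbound}.
\end{proof}

\section{The CLR bound for $d\ge5$ and its asymptotics}\label{sec:high}

In view of Proposition~\ref{prop:reduction}, it remains to eliminate the radial fraction from our estimates.

\begin{proof}[Proof of Theorem~\ref{thm:main} for $d\ge5$]
For $d=5$ we have $\Lambda_5=\frac{49}{27}$ and $0.5875\,\Lambda_5<1.071$. Since $A_5<4.097$, Corollary~\ref{cor:linear} gives
\[
R_5\le4.097\cdot1.071^{5/2}<4.87 .
\]
For $d=6$ we have $\Lambda_6=\frac{19}{12}$ and $0.6321\,\Lambda_6<1.0086$, so
\[
R_6\le\tfrac29\ee^3\cdot1.0086^3<4.58 .
\]

For $d\ge7$ the number
\[
\varepsilon_d\coloneqq1-\frac23\Lambda_d=\frac13-\frac{4d-\frac{16}3}{3(d-2)^2}
\]
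is positive. Fix $\eta_0\in(0,1)$. If $\eta\le\eta_0$ we use \eqref{eq:LTbound}, and otherwise we use \eqref{eq:linear} with $(\alpha,\beta)=(1,\frac23)$. This gives
\begin{equation}\label{eq:max}
R_d\le\max\{Q_1,Q_2\},\qquad Q_1\coloneqq B_d\big(1+\sqrt{\delta_d\eta_0}\big)^d,\qquad Q_2\coloneqq A_d(1-\varepsilon_d\eta_0)^{d/2}.
\end{equation}
Table~\ref{tab:Q} settles $d=7,8,9$ and also gives the entries of Table~\ref{tab:CLR} for $d=10,20,100$.

\begin{table}[ht]
\centering
\begin{tabular}{|c|c|c|c|c|c|c|}
\hline
$d$&7&8&9&10&20&100\\
\hline
$\eta_0$&0.17&0.20&0.22&0.25&0.25&0.11\\
$Q_1\le$&4.71&4.73&4.70&4.73&4.18&3.42\\
$Q_2\le$&4.72&4.78&4.78&4.70&4.13&2.97\\
\hline
\end{tabular}
\vspace{0.2cm}
\caption{Evaluation of \eqref{eq:max}.}\label{tab:Q}
\end{table}

Now let $d\ge10$. The function $d(4d-\frac{16}3)/(d-2)^2$ is decreasing and is less than $5.5$ at $d=10$. Hence $d\varepsilon_d\ge(d-5.5)/3$. Stirling's formula gives $A_d\le\sqrt{\pi d}\,\ee^{1/(6d)}$, and so
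\begin{equation}\label{eq:Q2}
\log Q_2\le\frac12\log(\pi d)+\frac1{60}-\frac{(d-5.5)\,\eta_0}6 .
\end{equation}
Take $\eta_0=\frac14$. The right-hand side of \eqref{eq:Q2} is then largest at $d=12$, where it is less than $1.57$. For the other term,
\[
\log Q_1\le\log\frac2{\sqrt3}+1-\frac1d+\frac4{3d^2}+\frac{\sqrt2\,d}{(d-2)\sqrt{d+2}} .
\]
This expression is less than $1.57$ at $d=10$. Its derivative in $d$ is at most $d^{-2}-2^{-1/2}(d+2)^{-3/2}$, which is negative for $d\ge10$. Thus $R_d\le\ee^{1.57}<4.87$ for all $d\ge10$.

For \eqref{eq:asym} we take $\eta_0=4(\log d)/d$. Then $Q_2\to0$ by \eqref{eq:Q2}, while
\[
Q_1\le\frac{2\ee}{\sqrt3}\exp\big(d\sqrt{\delta_d\eta_0}\big)=\frac{2\ee}{\sqrt3}+\mathcal O\Big(\frac{\sqrt{\log d}}d\Big).\qedhere
\]
\end{proof}

\section{The CLR bound in dimensions three and four}\label{sec:low}

In this section $(d,p)$ is $(3,3)$ or $(4,2)$. Let $S_d$ be the sharp constant in the Sobolev inequality $S_d\|w\|_{2p}^2\le\|\nabla w\|_2^2$. By \cite{Tal76}, $S_3=3(\pi/2)^{4/3}$ and $S_4=8\pi/\sqrt6$. The ratios $R^{\rm S}_d\coloneqq S_d^{-d/2}/\Lcl$ are therefore
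\[
R^{\rm S}_3=\frac8{\sqrt3},\qquad R^{\rm S}_4=3 .
\]

Fix a Lewis family $u$ and put $W\coloneqq r^{2b}$, so that $\int W^{d/2}=N$. Let $\lambda_1\le\lambda_2\le\dots$ be the reciprocals of the positive eigenvalues of the compact operator $W^{1/2}(-\Delta)^{-1}W^{1/2}$. They are the min-max values of the quotient $\int|\nabla w|^2/\int Ww^2$. Consequently, if $w_1,\dots,w_M\in H^1(\R^d)$ are orthonormal in $L^2(W\,\mathrm dx)$ and $g_1\ge\dots\ge g_M\ge0$, then
\begin{equation}\label{eq:kyfan}
\sum_{i=1}^Mg_i\lambda_i\le\sum_{i=1}^Mg_i\|\nabla w_i\|_2^2 .
\end{equation}
For equal weights this follows from the min-max principle, and the general case follows by summation by parts.

We normalize the eigenvalues by $\ell_i\coloneqq N\lambda_i/\cE$. Taking $w_i=u_i$ in \eqref{eq:kyfan} gives
\begin{equation}\label{eq:firstN}
\sum_{i=1}^N\ell_i\le N .
\end{equation}

\subsection{Tensor powers}

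If $R(u)$ is much larger than $R^{\rm S}_d$, then there must be further eigenvalues of moderate size besides the first $N$.

\begin{lemma}[Additional eigenvalues]\label{lem:tensor}
For every $m\ge p$,
\[
\sum_{i\ge1}(m-\ell_i)_+^{p+1}\ge N\Big(\frac{R(u)}{R^{\rm S}_d}\Big)^{p-1}\big(m-p+(p-1)\eta\big)^{p+1}.
\]
\end{lemma}

\begin{proof}
Let $\zeta=\omega^{\otimes p}$, which is a unit vector in $(\R^N)^{\otimes p}$, and let $v=r\zeta$, extended by zero to $\{r=0\}$. Then $v$ is Lipschitz and $|\nabla v|^2=|\nabla r|^2+p\,r^2|\nabla\omega|^2$. With $\mathrm d\nu=r^{2p}\,\mathrm dx$, consider the matrix
\[
G\coloneqq\int Wvv^{\mathsf T}\dd x=\int\zeta\zeta^{\mathsf T}\dd\nu .
\]
Let $g_1\ge\dots\ge g_M$ be its positive eigenvalues and $e_1,\dots,e_M$ corresponding orthonormal eigenvectors. Then $\sum_ig_i=N$. Applying \eqref{eq:kyfan} to $w_i=g_i^{-1/2}e_i\cdot v$, we find
\begin{equation}\label{eq:tensorenergy}
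\sum_ig_i\ell_i\le\frac N\cE\,(\Er+p\,\Ea)=N\big(p-(p-1)\eta\big).
\end{equation}

Next we show that the $g_i$ are small on average. For $z\in\{r>0\}$,
\[
\zeta(z)\cdot G\zeta(z)=\int\big(\omega(z)\cdot\omega(x)\big)^{2p}\dd\nu(x)=\|\omega(z)\cdot u\|_{2p}^{2p}.
\]
We use Jensen's inequality for the spectral measure of $G$ in the vector $\zeta(z)$, and then the Sobolev inequality:
\begin{equation}\label{eq:renyi}
\begin{split}
\sum_ig_i^{1+1/p}&=\int\zeta(z)\cdot G^{1/p}\zeta(z)\dd\nu(z)\le\int\|\omega(z)\cdot u\|_{2p}^2\dd\nu(z)\\
&\le\frac1{S_d}\int\big\|\nabla(\omega(z)\cdot u)\big\|_2^2\dd\nu(z)=\frac\cE{S_d}.
\end{split}
\end{equation}
The last equality holds because $\int\omega\omega^{\mathsf T}\dd\nu$ is the identity matrix, by \eqref{eq:lewis}.

Combining \eqref{eq:tensorenergy} and \eqref{eq:renyi} with H\"older's inequality gives
\[
N\big(m-p+(p-1)\eta\big)\le\sum_ig_i(m-\ell_i)_+\le\Big(\frac\cE{S_d}\Big)^{\frac p{p+1}}\Big(\sum_i(m-\ell_i)_+^{p+1}\Big)^{\frac1{p+1}} .
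\]
The lemma follows, since $(S_dN/\cE)^p=(R(u)/R^{\rm S}_d)^{2p/d}$ and $2p/d=p-1$.
\end{proof}

\subsection{Combination with Lieb's trace inequality}

Let $\Ei_j(z)=\int_1^\infty\ee^{-zt}t^{-j}\dd t$ denote the exponential integrals. For $a>0$ put
\[
F_a(\ell)\coloneqq\int_0^\infty\Big(\frac t\ell-a\Big)_+\ee^{-t}\,\frac{\mathrm dt}t=\frac{\Ei_2(a\ell)}\ell .
\]
Lieb's path integral inequality \cite{Lie76,Lie80} (see also \cite[Sections 8 and 9]{Sim05}), for the convex function $(\,\cdot-a)_+$, states the following. If $0\le U\in C_c(\R^d)$ and $k_i$ are the positive eigenvalues of $U^{1/2}(-\Delta)^{-1}U^{1/2}$, then
\[
\sum_iF_a(1/k_i)\le\int_0^\infty\!\!\int_{\R^d}\frac{(tU(x)-a)_+}{(4\pi t)^{d/2}}\dd x\,\frac{\mathrm dt}t=\Gamma\Big(\frac d2-1\Big)a^{1-d/2}\,\Lcl\int U^{d/2}\dd x .
\]
For $U=(\cE/N)W$ this becomes
\begin{equation}\label{eq:lieb}
\frac1N\sum_{i\ge1}F_a(\ell_i)\le\frac{\Gamma(\frac d2-1)\,a^{1-d/2}}{R(u)} .
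\end{equation}
Keeping only the first $N$ terms and using \eqref{eq:firstN} would reproduce Lieb's constants. The following lemma, proved in Appendix~\ref{app}, lets us bring in Lemma~\ref{lem:tensor} as well.

\begin{lemma}[A minorant]\label{lem:minorant}
Let $(a,m,c)=(\frac15,\,14,\,4.4\cdot10^{-6})$ if $p=3$, and $(a,m,c)=(\frac12,\,6,\,9\cdot10^{-4})$ if $p=2$. Then $H(\ell)\coloneqq F_a(\ell)-c\,(m-\ell)_+^{p+1}$ satisfies $H'(1)<0$ and
\[
H(\ell)\ge\max\big\{0,\ H(1)+H'(1)(\ell-1)\big\}\qquad\text{for all }\ell>0 .
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $d=3,4$]
Lemma~\ref{lem:minorant} and \eqref{eq:firstN} imply $\sum_{i\ge1}H(\ell_i)\ge NH(1)$. Write $R=R(u)$. By \eqref{eq:lieb} and Lemma~\ref{lem:tensor},
\begin{equation}\label{eq:final}
\frac{\Gamma(\frac d2-1)\,a^{1-d/2}}R\ge\Ei_2(a)+c\bigg[\Big(\frac R{R^{\rm S}_d}\Big)^{p-1}\big(m-p+(p-1)\eta\big)^{p+1}-(m-1)^{p+1}\bigg].
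\end{equation}
We combine this with \eqref{eq:linear} for $(\alpha,\beta)=(1.071,\,0.5875)$.

Let $d=3$ and suppose that $R\ge6.5$. Since $A_3<3.243$ and $\Lambda_3=\frac{13}3$, inequality \eqref{eq:linear} gives
\[
1.071+1.475\,\eta\ge(6.5/3.243)^{2/3}>1.589 ,
\]
so $\eta>0.35$. We also have $(R/R^{\rm S}_3)^2>1.98$ and $\Ei_2(\frac15)>0.5742$. The right-hand side of \eqref{eq:final} is therefore larger than
\[
0.5742+4.4\cdot10^{-6}\,\big(1.98\cdot11.7^4-13^4\big)>0.611 .
\]
The left-hand side is at most $\sqrt{5\pi}/6.5<0.610$. This contradiction shows that $R_3\le6.5$.

Let $d=4$ and suppose that $R\ge5.5$. Since $A_4=\ee^2/2$ and $\Lambda_4=\frac73$, inequality \eqref{eq:linear} gives
\[
1.071+0.3\,\eta\ge\sqrt{11}/\ee>1.22 ,
\]
so $\eta>0.496$. As $\Ei_2(\frac12)>0.3266$, the right-hand side of \eqref{eq:final} is larger than
\[
0.3266+9\cdot10^{-4}\,\big(\tfrac{11}6\cdot4.496^3-5^3\big)>0.364 .
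\]
The left-hand side is at most $2/5.5<0.3637$. Hence $R_4\le5.5$.
\end{proof}

\appendix

\section{An estimate on exponential integrals}\label{app}

The only non-elementary numerical input in this article consists of the following values. They follow from the tables of $\Ei_1$ in \cite[Chapter 5]{AS64} and the identity $\Ei_2(z)=\ee^{-z}-z\Ei_1(z)$, and each is accurate to within $10^{-6}$.
\[
\begin{array}{c|cccc}
z&0.2&0.5&1&1.5\\
\hline
\Ei_1(z)&1.222651&0.559774&0.219384&0.100020\\
\Ei_2(z)&0.574201&0.326644&0.148496&0.073101
\end{array}
\]

\begin{proof}[Proof of Lemma~\ref{lem:minorant}]
We first show that $H\ge0$. On $(0,m)$ let
\[
\psi(\ell)\coloneqq\log F_a(\ell)-(p+1)\log(m-\ell).
\]
The function $\Ei_2$ is the Laplace transform of a positive measure, so $F_a$ is log-convex. Hence
\[
\psi'(\ell)=-\frac{a\Ei_1(a\ell)}{\Ei_2(a\ell)}-\frac1\ell+\frac{p+1}{m-\ell},\qquad\psi''(\ell)\ge\frac{p+1}{(m-\ell)^2}.
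\]
If $\psi'(\ell_*)<0$ at some point $\ell_*$, then the minimum of $\psi$ lies to the right of $\ell_*$, and Taylor's formula gives
\[
\min\psi\ge\psi(\ell_*)-\frac{\psi'(\ell_*)^2(m-\ell_*)^2}{2(p+1)} .
\]
For $p=3$ take $\ell_*=5$. Then $\ee^{\psi(5)}>4.526\cdot10^{-6}$ and $-0.0511<\psi'(5)<0$, so $\min\ee^\psi>4.4\cdot10^{-6}$. For $p=2$ take $\ell_*=3$. Then $\ee^{\psi(3)}>9.02\cdot10^{-4}$ and $-0.018<\psi'(3)<0$, so $\min\ee^\psi>9\cdot10^{-4}$. In both cases $H\ge0$.

For $0<\ell\le2$ we have $a\ell\le1$, and therefore
\[
F_a''(\ell)\ge\frac{2\Ei_2(a\ell)}{\ell^3}\ge\frac{\Ei_2(1)}4>0.037>c\,p(p+1)\,m^{p-1}.
\]
Thus $H$ is convex on $(0,2]$, and on this interval it lies above its tangent at $\ell=1$. At $\ell=2$ the tangent has the value
\[
H(1)+H'(1)=-a\Ei_1(a)-c\,(m-1)^p(m-p-2)<0 .
\]
Since $H(1)\ge0$, it follows that $H'(1)<0$. So the tangent is negative on $[2,\infty)$, where $H\ge0$.
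\end{proof}

\end{document}
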